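# Globular hypercovers and the homotopy hypothesis for weak ω-categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the weak ω-categories of Batanin and Leinster form a proper combinatorial Quillen model category, whose homotopy theory is that of coinductively complete (∞,ω)-categories. For finite $n$, the models of any $(\infty,n)$-coherator likewise form a model category presenting the $(\infty,n)$-categories. For $n=0$ this turns the semi-model structure on Grothendieck ∞-groupoids into a Quillen model structure. We deduce the homotopy hypothesis for weak $m$-categories and $m$-groupoids for all $m$, and for Batanin's ω-groupoids. We also show that the semi-model structure of every cylinder coherator in the sense of Henry is a Quillen model structure. The main step is that a globular higher category is a hypercover of the (∞,ω)-category it generates.

*Keywords.* Weak ω-categories, coherators, homotopy hypothesis.

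## 1 Introduction

### 1.1 Motivations

A Grothendieck ∞-groupoid is a globular set with operations, prescribed by a freely generated contractible theory called a *coherator* ([G], [M], [A2]). The homotopy hypothesis says that these objects have the homotopy theory of spaces. Batanin [Ba], Leinster [Le] and Maltsiniotis [M] defined weak ω-categories in the same spirit. The corresponding problem is to compare them with the homotopical models of higher categories, such as Rezk's [R], which are known to agree with one another [BS].

Henry introduced the more flexible *cylinder coherators*. His main theorem [H, 5.1.2] gives their groupoids a semi-model structure, Quillen equivalent to spaces. He obtained the same conclusion for Grothendieck's coherators under a conjecture [H, 5.3.3]: gluing a $(j+1)$-globe along its source to a finitely cellular ∞-groupoid is a weak equivalence. Henry and Lanari proved the homotopy hypothesis in dimension 3 [HL]. A recent preprint of OpenAI [O] proves Henry's conjecture for all cellular objects. It thus obtains the semi-model structure and the homotopy hypothesis for every coherator in Ara's convention.

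These results have two limitations. They give semi-model structures, so they control such gluings only on cofibrant objects. More seriously, all cells must be invertible.

For Batanin–Leinster ω-categories, Fujii, Hoshino and Maehara have studied the expected weak equivalences and fibrations ([FHM1], [FHM2], [FHM3]), aiming at an analogue of the folk model structure on strict ω-categories [LMW]. To our knowledge, neither this model structure nor an equivalence with a homotopical model was known. For Batanin's ω-groupoids there are partial comparisons with spaces by Berger [Be] and Cisinski [Ci1]. For $m$-groupoids with $m$ arbitrary, a strategy is proposed in [T].

### 1.2 Results and outline

We remove both limitations. For $0\le n\le\omega$ we consider *$(\infty,n)$-coherators* (2.1.2). They include Grothendieck's coherators for $n=0$, in both Ara's and Maltsiniotis's conventions, and the Batanin–Leinster theory for $n=\omega$.

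The main result is Theorem 5.1.3. It says that the models of any $(\infty,n)$-coherator form a proper combinatorial Quillen model category, with the expected three classes of maps. This model category presents the $(\infty,n)$-categories if $n$ is finite, and the coinductively complete $(\infty,\omega)$-categories if $n=\omega$.

The proof does not use [O] and does not construct globular cylinders. Instead, we attach to a model $X$ the $(\infty,\omega)$-category $RX$ that it generates, and prove two facts:

- The map $X\to RX$ is a *hypercover*: up to equivalence, every cell of $RX$ whose boundary is lifted to $X$ can itself be lifted. This uses only the contractibility of the theory.
- Attaching cells to a set-valued model gives the same result among set-valued and among space-valued models. This uses only the freeness of the theory.

Section 2 contains the definitions and a connectivity estimate for Segal precategories. Sections 3 and 4 prove the two facts. Section 5 proves the main theorem and then treats three families of examples: Grothendieck and Batanin groupoids (5.2), weak $m$-categories and $m$-groupoids (5.3), and cylinder coherators (5.4). In the last case we show that "semi-model" can be replaced by "model" in [H, 5.1.2].

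All arguments are classical. We make no claim about the constructive questions raised in [H].

### 1.3 Preliminaries

**1.3.1.** We use ∞-categories as in [Lu1]. Sets are regarded as discrete spaces. A map of spaces is *surjective* if it is so on $\pi_0$.

Write $D_j$ for the $j$-globe, $\partial D_j$ for its boundary ($\partial D_0=\emptyset$), and $\mathrm{sk}_d$ for the $d$-skeleton of a globular set. A *pasting scheme* is a globular sum
$$D_{i_1}\amalg_{D_{j_1}}\cdots\amalg_{D_{j_{r-1}}}D_{i_r},$$
glued target to source. Pasting schemes form a full subcategory $\mathcal P$ of globular sets.

**1.3.2.** For a globular space $V$ and a globular set $G$, put $V(G)=\mathrm{Map}(G,V)$. For a *boundary* $s\in V(\partial D_j)$, let $\mathrm{Fill}_V(s)$ be the fibre of $V(D_j)\to V(\partial D_j)$ at $s$. It is the space of 0-cells of the iterated hom globular space $V(s)$. We write $s=(x,y)$ when $j>0$.

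A map $f:V\to V'$ is *$j$-surjective* if $\mathrm{Fill}_V(s)\to\mathrm{Fill}_{V'}(fs)$ is surjective for all $i\le j$ and all $s\in V(\partial D_i)$. Thus every map is $(-1)$-surjective, and $f$ is $(j+1)$-surjective exactly when it is surjective on 0-cells and $j$-surjective on homs. It is a *hypercover* if it is $j$-surjective for all $j$.

These classes are stable under composition, products, pullbacks and retracts. Induction on $j$ gives *cancellation*: if $f$ and $gf$ are $j$-surjective, so is $g$.

**1.3.3.** Let $\mathrm{Cat}_n$ be the ∞-category of $(\infty,n)$-categories, and let $\mathrm{Cat}_\omega$ be their limit along the core functors. We use the following standard facts ([R], [BS], [GH], [ORW]).

- $\mathrm{Cat}_\omega$ is presentable. The objects whose cells of dimension $>n$ are equivalences form the full subcategory $\mathrm{Cat}_n$, which is closed under colimits. $\mathrm{Cat}_0$ is the ∞-category of spaces.
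- Strict $n$-categories with no non-identity invertible cell, called *gaunt*, form a full subcategory, with their usual products, coproducts and homs. The free strict category on a pasting scheme is gaunt, and is the globular sum of its globes in $\mathrm{Cat}_\omega$.
- An object over a set is the coproduct of its fibres.
- Each $W$ has an underlying globular space, still written $W$, and this functor detects equivalences. Paths from $x$ to $y$ in $\mathrm{Fill}_W(s)$ are the same as equivalences $x\to y$. These form a union of components of $\mathrm{Fill}_W(x,y)$.

**1.3.4.** The nerve $N$ identifies $\mathrm{Cat}_\omega$ with the complete Segal objects in $\mathrm{Cat}_\omega$. Here $N_0W$ is the space of objects, and the fibre of $N_kW$ over $(x_0,\dots,x_k)$ is $\prod_i W(x_{i-1},x_i)$. The functor $N$ has a left adjoint $L$, defined on all simplicial objects.

A *precategory* on a set $S$ is a simplicial object $Y$ of $\mathrm{Cat}_\omega$ with $Y_0=S$. We write $Y(x_0,\dots,x_k)$ for the fibres of $Y_k\to S^{k+1}$, and "levelwise" refers to these fibres. We call $Y$ *Segal* if its *Segal maps*
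$$Y(x_0,\dots,x_k)\to\prod_iY(x_{i-1},x_i)$$
are equivalences.

Pulling $NW$ back along a map $S\to W$ gives a Segal precategory $W|_S$. The functor $L$, from precategories on $S$ to objects under $S$, is left adjoint to $W\mapsto W|_S$. We use Rezk's completion theorem in the following form ([Lu2, §1.2], [GH, §5], [Ha]):

*If $Y$ is Segal, then $Y\simeq(LY)|_S$ and $S\to LY$ is surjective on objects. If $S\to W$ is surjective on objects, then $L(W|_S)\simeq W$.*

## 2 Coherators and hypercovers

### 2.1 Definitions

**2.1.1.** A *globular theory* is a category $C$ with an identity-on-objects functor $\mathcal P\to C$ preserving globular sums. Let $\mathrm{Seg}(C)$ be the ∞-category of presheaves of spaces on $C$ that send globular sums to limits. Its set-valued objects form the category $\mathrm{Mod}(C)$ of *models*.

The value of $V\in\mathrm{Seg}(C)$ at $\theta$ is the space $V(\theta)$ of 1.3.2. We write $FG$ for the free model on a globular set $G$, so that $F\theta$ is the representable presheaf.

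The theory is *cellular* if it is the colimit of a sequence $\mathcal P=C_0\to C_1\to\cdots$ of the following kind. The theory $C_{m+1}$ is obtained from $C_m$ by freely adjoining a set of operations $\rho:D_j\to\theta_\rho$, each with a prescribed boundary $\partial\rho$ in the free $C_m$-model on $\theta_\rho$. Thus a model of $C_{m+1}$ is a model $X$ of $C_m$ with a chosen filler $\rho(t)$ of $t\circ\partial\rho$, for all $\rho$ and all $t\in X(\theta_\rho)$ (see [Bo]).

We call $C$ *graded* if moreover $\dim\theta_\rho\le j$ for every generating operation $\rho:D_j\to\theta_\rho$.

**2.1.2.** Fix $0\le n\le\omega$. Let $K_\theta$ be the free strict ω-category on $\theta$, with its cells of dimension $>n$ collapsed to identities. It is free on the pasting scheme obtained by replacing each dimension $i$ by $\min(i,n)$. Hence it is gaunt, and $\theta\mapsto K_\theta$ sends globular sums to colimits in $\mathrm{Cat}_n$.

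**Definition:** *An $(\infty,n)$-coherator is a cellular globular theory $C$, together with an extension of $\theta\mapsto K_\theta$ to a functor on $C$, such that the induced maps of globular sets $q:F\theta\to K_\theta$ are hypercovers.*

We refer to the last condition as *contractibility*.

**2.1.3.** Here are some examples.

- For $n=0$, contractibility says that every boundary in $F\theta$ has a filler. So Grothendieck's coherators, as defined in [M], are $(\infty,0)$-coherators. The variant used in [A2], [H] and [O] is treated in 5.2.1.
- The theory of Leinster's initial operad with contraction [Le] is a graded $(\infty,\omega)$-coherator. The contraction gives contractibility, and the cellular presentation is [A1, 6.7.15–6.7.16], completed by [Bo]. More generally, any contractible globular operad whose theory is cellular gives an $(\infty,\omega)$-coherator.
- For any $n$, one obtains an example by adjoining at each stage an operation for every boundary in $F\theta$ and every filler of its image in $K_\theta$.

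### 2.2 Surjectivity and the Segal condition

Let $\mathcal E_j$ be the class of $j$-surjective maps in $\mathrm{Cat}_\omega$. Let $\mathcal M_{-1}$ be the class of equivalences, and $\mathcal M_{j+1}$ the class of functors that are in $\mathcal M_j$ on all homs. The first point below is known ([LMRSW], [Lo]). We reprove it because the argument also gives the second.

**2.2.1. Proposition:** *Let $j\ge-1$.*

1. *$(\mathcal E_j,\mathcal M_j)$ is a factorization system on $\mathrm{Cat}_\omega$.*
2. *If a map $Y\to Y'$ of precategories on $S$ is levelwise $j$-surjective, then $LY\to LY'$ is $(j+1)$-surjective. In particular, $S\to LY$ is always surjective on objects.*
3. *If the Segal maps of $Y$ are $j$-surjective, then $Y\to(LY)|_S$ is levelwise $j$-surjective.*

**Proof:** Point 1 is trivial for $j=-1$. Assume it for $j$. Precategories on $S$ then inherit a levelwise factorization system. If $W\to W'$ is in $\mathcal M_{j+1}$, then $W|_S\to W'|_S$ is levelwise in $\mathcal M_j$, for any $S\to W$. By adjunction:

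$(*)$ $L$ sends levelwise $\mathcal E_j$-maps to maps left orthogonal to $\mathcal M_{j+1}$.

Given $g:A\to B$, choose $S\to A$ surjective on objects, and factor $A|_S\to Z\to B|_S$ levelwise. Both classes are stable under products and factorizations are unique, so $Z$ is Segal. By 1.3.4, $A\to LZ\to B$ is a map of $\mathcal E_{j+1}$ followed by a map of $\mathcal M_{j+1}$.

If $g\in\mathcal E_{j+1}$, then $g=L(A|_S\to B|_S)$, so $g$ is left orthogonal to $\mathcal M_{j+1}$ by $(*)$. Both classes are closed under retracts, so this proves 1 for $j+1$. Now $(*)$ gives 2 for $j$. For the last assertion of 2, take $j=-1$ and the map from the initial precategory on $S$.

For 3, factor $Y\to Z\to(LY)|_S$ levelwise. By the cancellation properties of a factorization system, the Segal maps of $Z$ lie in both $\mathcal E_j$ and $\mathcal M_j$. So $Z$ is Segal. The identity of $LY$ then factors as $LY\to LZ\to LY$. The first map is in $\mathcal E_{j+1}$ by 2, and the second is in $\mathcal M_{j+1}$ by 1.3.4. Both are therefore equivalences, and $Z\simeq(LY)|_S$. □

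### 2.3 Coinductive completion

**2.3.1.** The *reversible* cells of $W\in\mathrm{Cat}_\omega$ form the largest class $E$ of positive-dimensional cells with the following property: for each $u:x\to y$ in $E$, there are a cell $v:y\to x$ and cells $vu\to1_x$ and $uv\to1_y$ in $E$. We call $W$ *coinductively complete* if all its reversible cells are equivalences.

Every functor preserves reversible cells. A hypercover also reflects them: lifting $v$, and then the two witnesses, shows that the preimage of $E$ has the defining property.

The next proposition is contained in [ORW]; see also [GHe]. Here is a short proof from 2.2.1.

**2.3.2. Proposition:** *The coinductively complete objects form a reflective subcategory of $\mathrm{Cat}_\omega$, and the unit $W\to cW$ is a hypercover. A hypercover between coinductively complete objects is an equivalence.*

**Proof:** Let $W\to cW$ be the universal functor sending reversible cells to equivalences. It is a pushout of collapse maps $D_{i+1}\to D_i$ and is natural in $W$. Moreover, $\mathrm{Map}(cW,W')$ is a union of components of $\mathrm{Map}(W,W')$.

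Assume that $W\to cW$ is $j$-surjective for every $W$, which is trivial for $j=-1$. Choose $S\to W$ surjective on objects, and let $Z$ be obtained by applying $c$ levelwise to $W|_S$. By 2.2.1, $W\to LZ$ is $(j+1)$-surjective.

This functor inverts the reversible cells of dimension $\ge2$, hence also those of dimension 1. So it factors through $cW$. Conversely, $W|_S\to(cW)|_S$ factors through $Z$, so $W\to cW$ factors through $LZ$. Thus $W\to cW$ is a retract of $W\to LZ$, and is $(j+1)$-surjective.

So $W\to cW$ is a hypercover. A reversible cell of $cW$ then lifts to a reversible cell of $W$, and is therefore an equivalence. This proves the first assertion.

A hypercover $g:A\to B$ between coinductively complete objects reflects equivalences. So the map induced by $\mathrm{Fill}_A(s)\to\mathrm{Fill}_B(gs)$ on paths from $x$ to $y$ is a pullback of $\mathrm{Fill}_A(x,y)\to\mathrm{Fill}_B(gx,gy)$. All the maps on fillers are surjective, so by induction on $k$ they are all $k$-connected. Hence $g$ is an equivalence. □

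**2.3.3.** Let $\mathcal K_n\subset\mathrm{Cat}_n$ be the full subcategory of coinductively complete objects. For finite $n$ we have $\mathcal K_n=\mathrm{Cat}_n$, by descending induction on the dimension of a reversible cell.

## 3 The higher category generated by a model

In this section $C$ is an $(\infty,n)$-coherator and $X$ is any model of $C$. Cellularity will not be used.

### 3.1 Categories of diagrams

**3.1.1.** Let $C/X$ be the category of pairs $(\theta,\,x:F\theta\to X)$, and put
$$RX=\operatorname*{colim}_{(\theta,x)\in C/X}K_\theta\ \in\ \mathrm{Cat}_n .$$
As a presheaf of spaces, $X$ is the colimit of the $F\theta$ over $C/X$. So the maps $q$ induce a map of globular spaces $X\to RX$.

**3.1.2.** Let $d\ge0$, and let $\tau$ be a pasting scheme of dimension $\le d$, with set of $d$-cells $\tau_d$. Define a gaunt category
$$H_d(\tau,\theta)=\coprod_{b:\ \mathrm{sk}_{d-1}\tau\to F\theta}\ \ \prod_{e\in\tau_d}K_\theta(q\,b\,\partial e).$$
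Its objects are $\tau$-shaped diagrams which are weak below dimension $d$ and strict in dimension $d$. It is strictly functorial, covariantly in $\theta\in C$ and contravariantly for globular maps of $\tau$. Put
$$H_d(\tau)=\operatorname*{colim}_{(\theta,x)\in C/X}H_d(\tau,\theta)\ \in\ \mathrm{Cat}_\omega .$$

Sending $b$ to $xb$ defines a map from $H_d(\tau)$ to the set $X(\mathrm{sk}_{d-1}\tau)$. We write $H_d(\tau)_b$ for its fibres. For $s\in X(\partial D_d)$, put $H(s)=H_d(D_d)_s$. In particular $H(\emptyset)=RX$.

The $d$-cells of $\tau$ induce maps
$$\sigma_{d,\tau,b}:\ H_d(\tau)_b\longrightarrow\prod_{e\in\tau_d}H(b\,\partial e).$$

**3.1.3.** Let $\tau[k]$ be the pasting scheme obtained from $\tau$ by replacing each $d$-cell by a chain of $k$ composable $(d+1)$-cells. Its $d$-skeleton consists of $k+1$ copies of $\tau$ glued along $\mathrm{sk}_{d-1}\tau$.

**Proposition:** *There is a precategory $Y^\tau$ on the set $X(\tau)$, with $Y^\tau_k=H_{d+1}(\tau[k])$, and an equivalence $LY^\tau\simeq H_d(\tau)$ over $X(\mathrm{sk}_{d-1}\tau)$. Both are natural in $\tau$. The vertex maps and Segal maps are induced by the inclusions of $\tau[0]$ and $\tau[1]$ into $\tau[k]$.*

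**Proof:** A globular map $a:\tau\to F\theta$ determines an object $\bar a$ of $H_d(\tau,\theta)$. By contractibility, every object arises in this way.

The hom category from $\bar a$ to $\bar a'$ is $\prod_{e}K_\theta(qae,qa'e)$ if $a$ and $a'$ agree on $\mathrm{sk}_{d-1}\tau$. Otherwise it is empty. Comparing with the definition of $H_{d+1}$, we find
$$\bigl(H_d(\tau,\theta)|_{C(\tau,\theta)}\bigr)_k=H_{d+1}(\tau[k],\theta).$$
So the right-hand side is a simplicial gaunt category, strictly natural in $\theta$ and $\tau$, with the stated vertex and Segal maps. By 1.3.4, its image under $L$ is $H_d(\tau,\theta)$.

Let $Y^\tau$ be the colimit of these simplicial objects over $C/X$. Then $Y_0^\tau=\operatorname{colim}C(\tau,\theta)=X(\tau)$. Since $L$ preserves colimits, $LY^\tau\simeq H_d(\tau)$. □

**3.1.4.** The fibre $Y^\tau(a_0,\dots,a_k)$ is empty unless the $a_i$ have a common restriction $b$ to $\mathrm{sk}_{d-1}\tau$. In that case they define a map $a:\mathrm{sk}_d\,\tau[k]\to X$, and the fibre is $H_{d+1}(\tau[k])_a$.

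Thus $Y^\tau$ is a coproduct of precategories $Y^\tau_b$, and $LY^\tau_b\simeq H_d(\tau)_b$. Because $X$ is a model, the set of objects of $Y^\tau_b$ is
$$S_b=\prod_{e\in\tau_d}\mathrm{Fill}_X(b\,\partial e).$$

Take $\tau=D_d$. By 2.2.1(2), the map $\mathrm{Fill}_X(s)\to H(s)$ is surjective on objects. For $x,y\in\mathrm{Fill}_X(s)$, the unit of the adjunction gives a map
$$\nu_{x,y}:\ H(x,y)\longrightarrow H(s)(x,y).$$
Its source is the category that 3.1.2 attaches to the boundary $(x,y)$. Its target is a hom category of $H(s)$.

### 3.2 The hypercover theorem

The next argument is a quantitative form of Segal's delooping argument [S], applied in all dimensions at once. Each use of 3.1.3 gains one degree of surjectivity.

**3.2.1. Lemma:** *All the maps $\sigma_{d,\tau,b}$ and $\nu_{x,y}$ are hypercovers.*

**Proof:** Let $(P_j)$ be the statement that $\sigma_{d,\tau,b}$ is $j$-surjective for all $d$, $\tau$ and $b$. The statement $(P_{-1})$ is trivial. Assume $(P_j)$.

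The Segal maps of $Y^{D_d}_s$ are the maps $\sigma_{d+1,D_d[k],a}$, so they are $j$-surjective. By 2.2.1(3), every $\nu_{x,y}$ is $j$-surjective.

Now fix $d,\tau,b$ and put $W=\prod_{e}H(b\,\partial e)$. By 3.1.4, $S_b\to W$ is surjective on objects. So $\sigma_{d,\tau,b}:LY^\tau_b\to W$ is the image under $L$ of its adjoint $Y_b^\tau\to W|_{S_b}$. By the naturality in 3.1.3, the component of this adjoint at $(a_0,\dots,a_k)$ is the composite
$$H_{d+1}(\tau[k])_a\ \xrightarrow{\ \sigma\ }\ \prod_{e,i}H(a_{i-1}e,\,a_ie)\ \xrightarrow{\ \prod\nu\ }\ \prod_{e,i}H(b\,\partial e)(a_{i-1}e,\,a_ie).$$
Both arrows are $j$-surjective. By 2.2.1(2), $\sigma_{d,\tau,b}$ is $(j+1)$-surjective. This is $(P_{j+1})$. □

**3.2.2. Theorem:** *For every model $X$, the map $X\to RX$ is a hypercover.*

**Proof:** Let $X^{(d)}$ be the globular set whose $i$-cells are the $(d+i)$-cells of $X$. A $(d+i)$-cell of $F\theta$ has an iterated boundary $s:\partial D_d\to F\theta$, and its image under $q$ is an $i$-cell of $K_\theta(qs)$. This defines natural maps $(F\theta)^{(d)}\to H_d(D_d,\theta)$. Passing to colimits gives maps of globular spaces
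$$\eta_d:X^{(d)}\to H_d(D_d),$$
and $\eta_0$ is the map in the statement. By 3.1.4, each $\eta_d$ is surjective on 0-cells.

On cells of positive dimension, $\eta_d$ is the following composite over $X_d\times X_d$:
$$X^{(d+1)}\xrightarrow{\ \eta_{d+1}\ }H_{d+1}(D_{d+1})=Y_1^{D_d}\longrightarrow\bigl(H_d(D_d)|_{X_d}\bigr)_1 .$$
Indeed, for $F\theta$ this is an equality of strict maps, natural in $\theta$, and $X^{(d+1)}$ is the colimit of the $(F\theta)^{(d+1)}$.

So on the hom between parallel $d$-cells $x$ and $y$, the map $\eta_d$ is a summand of $\eta_{d+1}$ followed by $\nu_{x,y}$. Between non-parallel $d$-cells, both homs are empty. By 3.2.1, if all the $\eta_d$ are $j$-surjective, then they are all $(j+1)$-surjective. Induction on $j$ finishes the proof. □

## 4 Free constructions

We now compare cell attachments of set-valued and of space-valued models. We work with general sketches, so that the results also apply to cylinder coherators.

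### 4.1 Flat sketches

**4.1.1.** A *sketch* is a small ∞-category $T$ with a set of finite cocones. Let $\mathrm{Seg}(T)$ be the ∞-category of presheaves of spaces sending these cocones to limits. It is reflective in presheaves and closed under filtered colimits.

The reflected Yoneda functor $\ell:T\to\mathrm{Seg}(T)$ has a universal property: colimit-preserving functors out of $\mathrm{Seg}(T)$ correspond to functors out of $T$ sending the cocones to colimits [Lu1, 5.1.5.6 and 5.5.4.20].

Let $I$ be a set of maps $A\to B$ between finite colimits of representable presheaves. We define $W(A)$ and $\mathrm{Fill}_W(s)$, for $s\in W(A)$, as in 1.3.2. Take $X\in\mathrm{Seg}(T)$, maps $A_\lambda\to B_\lambda$ in $I$, and points $s_\lambda\in X(A_\lambda)$. The corresponding *cell attachment* is the pushout $X\to X^+$ in $\mathrm{Seg}(T)$. So a map $X^+\to W$ is a map $f:X\to W$ together with a point of each $\mathrm{Fill}_W(fs_\lambda)$.

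**Definition:** *$(T,I)$ is flat if the initial object of $\mathrm{Seg}(T)$ is set-valued, and every cell attachment to a set-valued object is an injection into a set-valued object.*

The construction in the next proof follows Nikolaus [N] and Bourke [Bo]. What we need is its universal property among space-valued objects.

**4.1.2. Lemma:** *Let $(T,I)$ be flat. Take a set of symbols $\rho$, each with an object $\theta_\rho\in T$, a map $A_\rho\to B_\rho$ in $I$, and a map of presheaves $\partial\rho:A_\rho\to\theta_\rho$. Let $T\to T'$ be an essentially surjective map of sketches. Suppose it identifies $\mathrm{Seg}(T')$ with the ∞-category of objects $W\in\mathrm{Seg}(T)$ equipped with maps $\rho:W(\theta_\rho)\to W(B_\rho)$ over $W(A_\rho)$. Then $(T',I)$ is flat.*

**Proof:** Let $Z,W\in\mathrm{Seg}(T')$, with $Z$ set-valued. A map $Z\to W$ consists of a map $f$ in $\mathrm{Seg}(T)$ and, for each $\rho$ and each $t\in Z(\theta_\rho)$, a path from $f(\rho(t))$ to $\rho(ft)$ in $\mathrm{Fill}_W(ft\,\partial\rho)$. Call these the *comparison paths*.

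Let $X\in\mathrm{Seg}(T')$ be set-valued, with a family of cells to attach. We build a sequence in $\mathrm{Seg}(T)$. Put $X^0=X$, and let $X^1$ be obtained by attaching the given cells. For $r\ge1$, obtain $X^{r+1}$ from $X^r$ by attaching one cell along $t\,\partial\rho$, for every $\rho$ and every $t\in X^r(\theta_\rho)\setminus X^{r-1}(\theta_\rho)$.

By flatness this is a sequence of injections of set-valued objects. Let $X^+$ be its union. Define $\rho(t)$ by the structure of $X$ if $t$ lies in $X$, and as the cell attached for $(\rho,t)$ otherwise. Then $X\to X^+$ is a map in $\mathrm{Seg}(T')$.

Let $M_r$ be the space of maps $f:X^r\to W$ in $\mathrm{Seg}(T)$, equipped with comparison paths for all $t$ in $X^{r-1}$. Then $\mathrm{Map}(X^+,W)=\lim_rM_r$.

A fibre of $M_{r+1}\to M_r$ is a product, over the new pairs $(\rho,t)$, of spaces of fillers equipped with a path to the filler $\rho(ft)$. These spaces are contractible. So $\mathrm{Map}(X^+,W)\simeq M_1$, which is the required universal property.

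For the initial object, omit $X^0$ and let $X^1$ be initial in $\mathrm{Seg}(T)$. □

**4.1.3. Lemma:** *Let $(T_m,I_m)$ be a sequence of flat sketches, with $I_m$ sent into $I_{m+1}$. Let $T$ be its colimit, with the union of the cocones and the union $I$ of the $I_m$. Then $(T,I)$ is flat.*

**Proof:** We have $\mathrm{Seg}(T)=\lim_m\mathrm{Seg}(T_m)$. Take a set-valued $X$ and a family of cells. Let $X_m^+\in\mathrm{Seg}(T_m)$ be obtained from $X|_{T_m}$ by attaching the cells whose type lies in $I_m$.

There are canonical maps $X^+_m\to X^+_{m+1}|_{T_m}$. The colimits $\operatorname{colim}_{m'\ge m}X^+_{m'}|_{T_m}$ define a set-valued object $X^+\in\mathrm{Seg}(T)$ into which $X$ injects. By cofinality of the diagonal,
$$\mathrm{Map}(X^+,W)=\lim_{m\le m'}\mathrm{Map}_{T_m}(X^+_{m'},W)\simeq\lim_m\mathrm{Map}_{T_m}(X^+_m,W).$$
This is the required universal property. For the initial object, take each $X^+_m$ to be initial. □

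**4.1.4. Lemma:** *Let $\mathcal A\subset\mathrm{Seg}(T)$ be a small full subcategory containing $\ell(T)$. Choose finite cocones in $\mathcal A$ which are colimits in $\mathrm{Seg}(T)$ and include those coming from $T$. If every object of $\mathcal A$ is built from $\ell(T)$ by finitely many of these colimits, then restriction $\mathrm{Seg}(\mathcal A)\to\mathrm{Seg}(T)$ is an equivalence.*

**Proof:** Let $u$ be the left adjoint of restriction. Let $v:\mathrm{Seg}(\mathcal A)\to\mathrm{Seg}(T)$ be the colimit-preserving extension of the inclusion. Since $vu\ell\simeq\ell$, we have $vu\simeq\mathrm{id}$.

The representable presheaf $\mathcal A(-,a)$ restricts to $a$, so there is a counit $ua\to\mathcal A(-,a)$. It is an equivalence for $a\in\ell(T)$, and both sides send the chosen cocones to colimits. So it is an equivalence for all $a$, and $uv\simeq\mathrm{id}$. □

### 4.2 Cell attachments in a cellular theory

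We regard a globular theory as a sketch through its globular sums, and take $I=\{\partial D_j\to D_j\}$.

**4.2.1. Proposition:** *Every cellular globular theory $C$ is flat. If $C$ is graded, attaching cells of dimension $>d$ to a model does not change its cells of dimension $\le d$.*

The second assertion is also proved, by another method, in [O].

**Proof:** By 4.1.4, $\mathrm{Seg}(\mathcal P)$ is the ∞-category of globular spaces. Cell attachments are then objectwise pushouts along injections, so $C_0$ is flat.

Assume that $C_m$ is flat. For a new operation $\rho:D_j\to\theta_\rho$, let $P$ be the poset of cells of $\partial D_j$. The boundary of $D_j$ and $\partial\rho$ are two cocones on $P$ in $C_m$. Form $T'$ by gluing the join $P\star[1]$ to $C_m$ along $P\star\{0,1\}$, as an ∞-category, for every $\rho$.

Extending $W\in\mathrm{Seg}(C_m)$ to $T'$ amounts to giving maps $W(\theta_\rho)\to W(D_j)$ over $W(\partial D_j)$. So $T'$ is flat by 4.1.2, and the set-valued objects of $\mathrm{Seg}(T')$ are the models of $C_{m+1}$.

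Each $\ell\theta$ is built from the initial object by cell attachments, so it is set-valued. It is therefore the free $C_{m+1}$-model on $\theta$, and these objects span a copy of $C_{m+1}$. By 4.1.4, $\mathrm{Seg}(C_{m+1})\simeq\mathrm{Seg}(T')$, so $C_{m+1}$ is flat. Now 4.1.3 shows that $C$ is flat.

The second assertion follows along the same induction. In the proof of 4.1.2, suppose that $X^{r-1}$ and $X^r$ agree in dimensions $\le d$. A new $t$ then has $\dim\theta_\rho>d$. By gradedness, the cell attached for it has dimension $>d$. □

A *cofibration* in $\mathrm{Mod}(C)$ is a retract of a sequential composite of pushouts of coproducts of the maps $F\partial D_j\to FD_j$.

**4.2.2. Corollary:** *Let $C$ be cellular.*

1. *The inclusion $\mathrm{Mod}(C)\to\mathrm{Seg}(C)$ preserves the initial object and pushouts along cofibrations.*
2. *Cofibrations have the left lifting property, in $\mathrm{Seg}(C)$, against all hypercovers.*
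3. *Any map from a model $X$ to an object $V\in\mathrm{Seg}(C)$ factors as a cofibration of models $X\to Z$ followed by a hypercover $Z\to V$.*

**Proof:** By 4.2.1, the inclusion preserves the initial object and cell attachments. It also preserves sequential colimits. This gives 1 and 2.

For 3, attach a cell to $X$ for every boundary $s$ in $X$ and every component of the space of fillers of its image in $V$. By 4.2.1, the map to $V$ extends, sending each new cell to its component. Repeat countably many times. Every boundary in the colimit $Z$ appears at a finite stage, so $Z\to V$ is a hypercover. □

## 5 The model structure and examples

### 5.1 The main theorem

**5.1.1.** Let $C$ be an $(\infty,n)$-coherator. An object $Y\in\mathcal K_n$ defines an object $\theta\mapsto\mathrm{Map}(K_\theta,Y)$ of $\mathrm{Seg}(C)$, with the same underlying globular space. We denote it again by $Y$.

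This functor has a left adjoint $|-|:\mathrm{Seg}(C)\to\mathcal K_n$, and $|X|=cRX$ for a model $X$. By 3.2.2 and 2.3.2, **the unit $\eta:X\to|X|$ is a hypercover for every model $X$.**

By contractibility, $C$ has operations lifting the strict identities and the strict composition of $j$-cells along $(j-1)$-cells, with the usual sources and targets. Choose such operations, and define the reversible cells of a model as in 2.3.1. The argument given there shows that a cell $u$ of $X$ is reversible if and only if $\eta u$ is an equivalence. In particular, the choice does not matter.

The following notions are those of [LMW], [FHM2] and [FHM3].

**Definition:** *A map of models $f:X\to X'$ is:*

- *an ω-equivalence if, for every boundary $s$ in $X$ and every $x'\in\mathrm{Fill}_{X'}(fs)$, there are $x\in\mathrm{Fill}_X(s)$ and a reversible cell $fx\to x'$;*
- *an equifibration if, for every cell $x$ of $X$, every reversible cell with source $fx$ lifts to a reversible cell with source $x$.*

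**5.1.2. Lemma:** *Let $f:X\to X'$ be a map of models, and put $V_f=X'\times_{|X'|}|X|$ in $\mathrm{Seg}(C)$.*

1. *For $Y\in\mathcal K_n$, a map $X\to Y$ is a hypercover if and only if $|X|\to Y$ is an equivalence.*
2. *$f$ is an ω-equivalence if and only if $|f|$ is an equivalence.*
3. *$f$ is an equifibration if and only if $X\to V_f$ is a hypercover.*

**Proof:** Point 1 follows from cancellation and 2.3.2.

Every filler of $\eta fs$ in $|X'|$ comes from $X'$. Two fillers in $X'$ have equivalent images exactly when a reversible cell joins them. So $f$ is an ω-equivalence exactly when $\eta f:X\to|X'|$ is a hypercover, and 2 follows from 1.

For 3, let $s$ be a boundary in $X$. Up to equivalence, a filler of $s$ in $V_f$ is a triple $(x',\eta x_0,\gamma)$. Here $x'$ fills $fs$, $x_0$ fills $s$, and $\gamma$ is a path of fillers from $\eta fx_0$ to $\eta x'$. We may take $\gamma=\eta u$ for a reversible cell $u:fx_0\to x'$.

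If $f$ is an equifibration, lift $u$ to a reversible cell $x_0\to x$. Its image in $|X|$ identifies the triple with the image of $x$. So $X\to V_f$ is a hypercover.

Conversely, assume that $X\to V_f$ is a hypercover, and let $u:fx_0\to x'$ be reversible. Lifting the triple $(x',\eta x_0,\eta u)$ gives a cell $x$ with $fx=x'$, and an equivalence $\delta:\eta x_0\to\eta x$ with $|f|\delta\simeq\eta u$. Then $(u,\delta)$ fills the boundary $(x_0,x)$ in $V_f$. A lift of it to $X$ lies over $u$, and is reversible because $\delta$ is an equivalence. □

**5.1.3. Theorem:** *Let $0\le n\le\omega$, and let $C$ be an $(\infty,n)$-coherator.*

1. *The cofibrations, the equifibrations and the class $\mathcal W$ of ω-equivalences form a proper combinatorial Quillen model structure on $\mathrm{Mod}(C)$. Every object is fibrant.*
2. *The functor $|-|$ induces an equivalence of ∞-categories*
$$\mathrm{Mod}(C)[\mathcal W^{-1}]\simeq\mathcal K_n .$$
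*The right-hand side consists of all $(\infty,n)$-categories if $n$ is finite, and of the coinductively complete $(\infty,\omega)$-categories if $n=\omega$.*
3. *The model categories of any two $(\infty,n)$-coherators are related by Quillen equivalences in both directions, compatible with the equivalences in 2.*

**Proof:**

*Model axioms.* The category $\mathrm{Mod}(C)$ is locally finitely presentable. By 5.1.2(2), $\mathcal W$ satisfies two-out-of-three. All three classes are closed under retracts.

A hypercover of models lies in $\mathcal W$. If $f\in\mathcal W$, then $V_f\simeq X'$. So by 5.1.2(3), the equifibrations in $\mathcal W$ are exactly the hypercovers. Corollary 4.2.2 then gives one lifting axiom and one factorization axiom.

Consider a square from a cofibration $A\to B$ in $\mathcal W$ to an equifibration $f:X\to X'$. Since $|A|\simeq|B|$, the map $A\to V_f$ extends to $B$ over $X'$. By 4.2.2(2), the extension lifts along $X\to V_f$, under $A$. As $\mathrm{Mod}(C)$ is full in $\mathrm{Seg}(C)$, this is a strict diagonal filler.

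For an arbitrary $f$, factor $X\to V_f$ as a cofibration $X\to Z$ followed by a hypercover. The projection $V_f\to|X|$ is a pullback of $\eta_{X'}$, so $Z\to|X|$ is a hypercover. Hence $|Z|\simeq|X|$, and $X\to Z$ lies in $\mathcal W$. Moreover, $Z\to V_f$ is then the map that 5.1.2(3) associates with $Z\to X'$. So $Z\to X'$ is an equifibration. This proves the model axioms.

*Properness.* Every map $X\to1$ is an equifibration, because identities are reversible. So all objects are fibrant, and the structure is right proper. It is left proper because $|-|$ preserves pushouts along cofibrations, by 4.2.2(1).

*Generating trivial cofibrations.* The identity of the generating $j$-cell defines a map $FD_{j+1}\to K_{D_j}$. Factor it as a cofibration $FD_{j+1}\to E_j$ followed by a hypercover. The generating $(j+1)$-cell is reversible in $E_j$. The source map $FD_j\to E_j$ is a trivial cofibration, by 5.1.2.

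If $u$ is a reversible $(j+1)$-cell of a model $X'$, then $\eta u:FD_{j+1}\to|X'|$ factors through $K_{D_j}$. By 4.2.2(2), $u$ extends to $E_j\to X'$. So any map with the right lifting property against all the $FD_j\to E_j$ is an equifibration. This completes the proof of 1.

*Proof of 2.* We use the approximation argument of [Ci2, §7.6]. The induced functor $\Phi:\mathrm{Mod}(C)[\mathcal W^{-1}]\to\mathcal K_n$ preserves finite colimits by 4.2.2(1), and is conservative by 5.1.2(2). By 4.2.2(3) and 5.1.2(1), every map $\Phi X\to Y$ is equivalent, under $\Phi X$, to the image of a map $X\to Z$. Taking $X$ initial shows that $\Phi$ is essentially surjective.

Take maps $B\leftarrow A\to X$ in the localization, and a map $\Phi B\to\Phi X$ under $\Phi A$. The induced map $\Phi(B\amalg_AX)\to\Phi X$ is the image of some map $B\amalg_AX\to Z$. By conservativity, $X\to Z$ is an equivalence. So the given map comes from a map $B\to X$ under $A$.

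Apply this to $A=S^k\otimes B\to B$, for all $k\ge-1$. It shows that $\mathrm{Map}(B,X)\to\mathrm{Map}(\Phi B,\Phi X)$ has the lifting property, up to homotopy, against every $S^k\to *$. It is therefore an equivalence.

*Proof of 3.* Let $C'$ be another $(\infty,n)$-coherator. Its contractibility lets us choose images for the generating operations of $C$, stage by stage. This gives a map of theories $g:C\to C'$ compatible with $\theta\mapsto K_\theta$.

The right adjoint $g^*:\mathrm{Mod}(C')\to\mathrm{Mod}(C)$ does not change underlying globular sets. So $g^*X\to|X|$ is a hypercover, and $|g^*X|\simeq|X|$ naturally. By 5.1.2, $g^*$ preserves fibrations and weak equivalences. By 2, it is a right Quillen equivalence. □

### 5.2 Grothendieck and Batanin groupoids

**5.2.1.** In [A2], [H] and [O], a coherator is a graded cellular theory in which every boundary $\partial D_j\to F\theta$ with $\dim\theta\le j$ has a filler. Such a theory is an $(\infty,0)$-coherator (compare [La]).

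Indeed, for any $\theta$ and $j\ge1$, let $\theta'\subset\theta$ be the $j$-dimensional source of $\theta$. It is a pasting scheme of dimension $\le j$ containing all the cells of $\theta$ of dimension $<j$. By 4.2.1, any $\partial D_j\to F\theta$ factors through $F\theta'$, where it has a filler.

For $n=0$ every cell is reversible, since $|X|$ is a space. The ω-equivalences are then the maps inducing bijections on $\pi_0$ and on all homotopy groups [A2, Theorem 4.18]. The equifibrations are the maps with the right lifting property against the source maps $FD_j\to FD_{j+1}$.

**5.2.2. Corollary:** *For a Grothendieck coherator in either convention, the ∞-groupoids form a proper Quillen model category. For every ∞-groupoid $X$, cofibrant or not, and every $j$-cell of $X$, the map*
$$X\to X\amalg_{FD_j}FD_{j+1}$$
*is a weak equivalence. The fundamental ∞-groupoid functor $\Pi_\infty:\mathrm{Top}\to\mathrm{Mod}(C)$ is a right Quillen equivalence.*

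**Proof:** The first two assertions follow from 5.1.3 and 5.2.1.

The left adjoint of $\Pi_\infty$ sends $FD_j$ to the $j$-ball [M]. It sends boundary inclusions to sphere inclusions, and source maps to hemisphere inclusions. So it is left Quillen. By 5.1.3, its derived functor is a colimit-preserving endofunctor of spaces that fixes the point. Such a functor is an equivalence. □

The case $n=0$ of the next statement is the homotopy hypothesis for Batanin's ω-groupoids.

**5.2.3. Corollary:** *Let $n$ be finite. The Batanin–Leinster ω-categories whose cells of dimension $>n$ are reversible, localized at the ω-equivalences, form the ∞-category $\mathrm{Cat}_n$.*

**Proof:** By 5.1.1, these are the models $X$ with $|X|\in\mathrm{Cat}_n$. They form a full subcategory closed under weak equivalences. Mapping spaces in its localization are computed by the same three-arrow zigzags as in the whole model category [BK]. So its localization is the corresponding full subcategory of $\mathcal K_\omega$. □

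### 5.3 Weak m-categories and m-groupoids

**5.3.1.** Let $m\ge0$. A model is *$m$-truncated* if, for all $j\ge m$, the source and target maps $X_{j+1}\to X_j$ are equal and bijective. For Leinster's operad, these are his weak $m$-categories [Le, §9.3]. The $m$-truncated models form a full subcategory $\mathrm{Mod}_m(C)$ closed under limits and filtered colimits. It is therefore reflective and locally presentable.

Let $\mathcal K_n^{\le m}$ consist of the $Y\in\mathcal K_n$ such that $Y(s)$ is a set for every $s\in Y(\partial D_m)$. For $n=0$ these are the homotopy $m$-types. For $n\ge m$ they are the $(m,m)$-categories, that is, the weak $m$-categories of the homotopical approach.

**5.3.2. Theorem:** *Let $C$ be a graded $(\infty,n)$-coherator. Then $\mathrm{Mod}_m(C)$ is a combinatorial Quillen model category, with the fibrations and weak equivalences of $\mathrm{Mod}(C)$. The functor $|-|$ identifies its localization with $\mathcal K_n^{\le m}$.*

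**Proof:** Let $\mathcal B$ be the category of models $X$ with $|X|\in\mathcal K_n^{\le m}$.

Let $X$ be $m$-truncated and $s\in X(\partial D_m)$. Each hom of $|X|(\eta s)$ receives a hypercover from the empty or the terminal globular set. By cancellation and 2.3.2, it is empty between distinct cells of $X$, and terminal otherwise. So $|X|(\eta s)$ is a set, and $X\in\mathcal B$.

By 4.2.1, $F\,\mathrm{sk}_{m-1}\theta\to F\theta$ is bijective in dimensions $<m$. So every map $F\theta\to F\theta'$ restricts uniquely to the free models on the skeleta. Hence, for $V\in\mathrm{Seg}(C)$, the formula
$$V^\flat(\theta)=\mathrm{Map}(F\,\mathrm{sk}_{m-1}\theta,V)=V(\mathrm{sk}_{m-1}\theta)$$
defines an object of $\mathrm{Seg}(C)$, with a natural map $V\to V^\flat$.

For $X\in\mathcal B$, put $tX=X^\flat\times_{|X|^\flat}|X|$. It agrees with $X$ below dimension $m$. For $s\in X(\partial D_m)$, the globular space $tX(s)$ is constant on the set $|X|(\eta s)$. So $tX$ is an $m$-truncated model, and $X\to tX$ is a hypercover. This map is natural and surjective, and it is invertible when $X$ is $m$-truncated. It is therefore the reflection of $X$ into $\mathrm{Mod}_m(C)$.

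Let $X$ be $m$-truncated, and let $X\to Z\to X\times X$ be a path object in $\mathrm{Mod}(C)$. Then $Z\in\mathcal B$. The map $tZ\to X\times X$ is an equifibration, because cells of $tZ$ lift to $Z$. So $tZ$ is an $m$-truncated path object for $X$. As all objects are fibrant, Quillen's path object argument [Q, II.4] transfers the model structure to $\mathrm{Mod}_m(C)$.

For a cofibrant replacement $QX\to X$ in $\mathrm{Mod}(C)$, the derived counit $tQX\to X$ is a weak equivalence. So the inclusion is fully faithful on localizations. Its essential image consists of the objects of $\mathcal B$, and 5.1.3 concludes the proof. □

### 5.4 Cylinder coherators

In this subsection we use the terminology of [H].

**5.4.1.** A cofibration category $\mathcal A$ is a sketch, through its initial object and its pushouts along cofibrations. We take for $I$ its cofibrations. The set-valued objects of $\mathrm{Seg}(\mathcal A)$ form Henry's category $\widetilde{\mathcal A}$. For a cylinder coherator $\mathcal C$, we use the following results of [H].

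(a) [H, §2.4] The category $\widetilde{\mathcal C}$ is a semi-model category with all objects fibrant, generated by the cofibrations and trivial cofibrations of $\mathcal C$. For a cofibration $A\to B$ of $\mathcal C$ and $x:A\to X$, let $\pi_{B/A}(X,x)$ be the set of extensions of $x$ to $B$, up to homotopy relative to $A$. The weak equivalences are the maps that are bijective on all these sets. Restriction along a morphism of cylinder categories preserves fibrations and weak equivalences.

(b) [H, §§4.3 and 5.2] There is a morphism $\gamma$ from $\mathcal C$ to finite CW-complexes with the following property. For a cofibration $A\to B$ and a map $A\to A'$, every map $\gamma B\to\gamma A'$ under $\gamma A$ is homotopic, relative to $\gamma A$, to the image of a map under $A$.

(c) [H, §§3.2 and 4.1] Let $F_*$ be the free pre-cylinder category on one object. The small object argument factors $F_*\to\mathcal C$ through a cylinder coherator $\mathcal C'$ and a fibration $r:\mathcal C'\to\mathcal C$. Here $\mathcal C'$ is built from $F_*$ by freely adjoining factorizations and retractions. The fibration $r$ has a section $i$, because $F_*\to\mathcal C$ is a trivial cofibration. In each free extension, the cofibrations are the finite composites of pushouts of old and adjoined cofibrations.

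**5.4.2. Lemma:** *The sketch $\mathcal C'$ is flat.*

**Proof:** A factorization of $A\to Z$ consists of a cofibration $A\to B$ and a retraction of $Z\to Z\amalg_AB$. So, as a cofibration category, $\mathcal C'$ is the colimit of a sequence of free extensions $\mathcal A\to\mathcal A'$ of two kinds. The first kind adjoins retractions of cofibrations. The second adjoins cofibrations $A\to B$ with $B$ new. The sequence starts with the category $F_*$ of finite sets, which is flat because $\mathrm{Seg}(F_*)$ is the ∞-category of spaces.

Suppose $\mathcal A$ is flat, and let $T'$ be obtained by adjoining the same data to $\mathcal A$ as an ∞-category. For the first kind, $T'$ is flat by 4.1.2.

For the second kind, an object of $\mathrm{Seg}(T')$ is an object $W\in\mathrm{Seg}(\mathcal A)$ with spaces $W(B)\to W(A)$. Attaching an old cell leaves the $W(B)$ unchanged, and attaching a new cell adds one point to one of them. So $T'$ is again flat.

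In both cases, $\widetilde{\mathcal A'}$ consists of the set-valued objects of $\mathrm{Seg}(T')$. By flatness and (c), the full subcategory $\mathcal A'\subset\mathrm{Seg}(T')$ satisfies the hypotheses of 4.1.4. So $\mathrm{Seg}(\mathcal A')\simeq\mathrm{Seg}(T')$. As its cofibrations are finite composites of cell attachments, $\mathcal A'$ is flat. We conclude by 4.1.3. □

**5.4.3. Theorem:** *For every cylinder coherator $\mathcal C$, the semi-model structure on $\widetilde{\mathcal C}$ is a Quillen model structure.*

**Proof:** We must show that every map with the left lifting property against fibrations is a weak equivalence.

We first treat $\mathcal C'$. The functor $\gamma$ of (b) extends to a colimit-preserving functor $|-|$ from $\mathrm{Seg}(\mathcal C')$ to spaces. For set-valued $X$, we claim that $\pi_{B/A}(X,x)$ is the set of components of the space of maps $\gamma B\to|X|$ under $\gamma A$.

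The category $\mathcal C'/X$, with the classes of maps inherited from $\mathcal C'$, is a category of cofibrant objects. So its localization $\mathcal J$ has finite colimits [Ci2, §7.5], and in particular is filtered. Localization functors are cofinal, so $|X|=\operatorname{colim}_{\mathcal J}\gamma$.

By compactness, a map $\gamma B\to|X|$ under $\gamma A$ factors through $\gamma A'$, for some arrow $(A,x)\to(A',x')$ of $\mathcal J$. After replacing $A'$ by a weakly equivalent object, this arrow comes from $\mathcal C'/X$, by Brown's calculus of fractions [Br]. Now (b) gives the surjectivity in the claim. Applying surjectivity to a relative cylinder $B\amalg_AB\to I_AB$ gives injectivity.

So a map inverted by $|-|$ is a weak equivalence. By 5.4.2, $|-|$ inverts all pushouts in $\widetilde{\mathcal C'}$ of coproducts of generating trivial cofibrations. It also inverts their sequential composites and retracts. This proves the theorem for $\mathcal C'$.

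Now let $X'\in\widetilde{\mathcal C}$. Applying $i^*$ to a path object of $r^*X'$ gives a path object of $X'$, by (a). Let $f:X\to X'$ have the left lifting property against fibrations. It has a retraction $g$, because $X$ is fibrant. The map $(\mathrm{id},fg)$ lifts to the path object of $X'$, so $fg$ is a weak equivalence by two-out-of-three. As $f$ is a retract of $fg$, it is a weak equivalence. □
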